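\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\KK}{\mathbb{K}}

\title{The Tate conjecture for ample divisors via Hyodo--Kato cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
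Let $P$ be a smooth projective variety over $\Q$ of dimension at least $4$, with good reduction at $p$. We study the $p$-adic Galois representations on the variable cohomology of the smooth divisors of large degree in $P$. The divisors may have arbitrarily bad reduction, provided that their special fiber has no singular point of small degree. This condition is empty when the special fiber of $P$ has no point of small degree. We prove that the divisors whose Galois image is not open lie in a proper Zariski closed subset of the linear system, on every component of which the monodromy drops (Theorem~\ref{thm:main}). For the hypersurfaces of projective space satisfying our condition, this gives the Tate conjecture and semisimplicity outside a proper closed subset, and the Mumford--Tate conjecture for all but finitely many Hodge generic ones. We also show that, over a $p$-adic field, the local Galois representation of a very general such divisor determines its Hodge structure among all smooth projective varieties (Theorem~\ref{thm:local}). The main tools are a description of the Hyodo--Kato Frobenius near a horizontal divisor, which needs no integral model, and a bound for the multiplicities of its eigenvalues in the case of bad reduction.
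\end{abstract}

\maketitle
\tableofcontents

\section{The geometric setup}

\subsection{Notation}\label{sub:not}

Let $p$ be a prime, let $K$ be a finite extension of $\Q_p$ and let $k$ be its residue field, of cardinality $q$. We write $C$ for the completion of an algebraic closure $\overline K$ and $\Qb$ for the algebraic closure of $\Q$ in $C$. We identify $C$ with the field of complex numbers by means of a fixed isomorphism, so that varieties over $K$ have Hodge structures. We fix an element $w\in G_K=\mathrm{Gal}(\overline K/K)$ lifting the geometric Frobenius of $k$.

If $\varphi$ is an automorphism of a finite dimensional $C$-vector space $D$, we denote by $m(\varphi)$ the largest dimension of a generalized eigenspace. For any two $\varphi$-stable subquotients $U$, $U'$ of $D$, the generalized eigenspace of $\varphi$ on $\Hom(U,U')$ for the eigenvalue $1$ has dimension at most
\begin{equation}\label{eq:hom}
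m(\varphi)\dim U .
\end{equation}
The \emph{weights} of a filtered vector space are the integers $i$, counted with multiplicity $\dim\mathrm{gr}^i$.

\subsection{Setting}\label{sec:setting}

Let $\mathcal P\subset\mathbb P^N_{\mathbb Z_{(p)}}$ be a smooth closed subscheme with geometrically connected fibers of dimension $n+1\geq3$, and let $P$ be its generic fiber. For $d\geq1$ let $B\subset|\mathcal O_P(d)|$ be the open subvariety parametrizing smooth divisors. All asymptotic statements refer to $d\to\infty$, the other data being fixed, and are uniform on $B$.

For a point $x$ of $B$ let $X_x\subset P$ be the corresponding divisor. Its \emph{variable cohomology} $V_x$ is the kernel of the Gysin map from $\rH^n(X_x)$ to $\rH^{n+2}(P)(1)$. We use its Betti realization $V_{x,\mathrm B}$, its $p$-adic realization $V_{x,p}$ and its de Rham realization, which is the fiber of a filtered vector bundle with connection $(\mathcal E,\nabla,\Fil)$ on $B$. Let $r$ be its dimension and $h_0,\dots,h_n$ its Hodge numbers. The cup product is non-degenerate on $V_x$. We write $G$ for the identity component of its isometry group, either $\mathrm{SO}_r$ or $\mathrm{Sp}_r$, and $\g$ for the Lie algebra of $G$.

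\begin{definition}\label{def:regular}
Let $M\geq1$. A point $x\in B(K)$ is \emph{$M$-regular} if the special fiber of the Zariski closure of $X_x$ in $\mathcal P_{\mathcal O_K}$ is smooth at each of its closed points of degree at most $M$ over $k$.
\end{definition}

Nothing is required at the other points; for instance the special fiber may be non-reduced. If $\mathcal P_k$ has no closed point of degree at most $M$, every point of $B(K)$ is $M$-regular.

The \emph{monodromy algebra} of a local system on an irreducible complex variety is the Lie algebra of the Zariski closure of its monodromy group over the smooth locus. It does not change under dominant pull-back. For the local systems considered here it is semisimple by \cite[\S4.2]{HodgeII}.

\begin{definition}\label{def:small}
An irreducible closed subvariety $S\subset B_C$ is \emph{small} if the monodromy algebra of the variable cohomology over $S$ is different from $\g$.
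\end{definition}

Points are small. Since the monodromy algebra can be computed in \'etale cohomology, the conjugates of a small subvariety under $\mathrm{Aut}(C)$ are small.

Let $f_j$ be the $j$-fold convolution of the characteristic function of $[0,1]$, and put $a_i=f_{n+2}(i+1)$ for $0\leq i\leq n$. The $a_i$ are the Eulerian numbers divided by $(n+1)!$, and their sum is $1$.

\begin{lemma}\label{lemma:hodge}
We have $r\sim\deg(P)\,d^{n+1}$, $h_i\sim a_ir$ and $\dim B\sim a_0r$. For $d$ large $B_C$ is not small. If $n\geq3$, then $a_1\geq11a_0$ and $\sum_ia_i^2<1/2$.
\end{lemma}

\begin{proof}
For projective space, Griffiths' description shows that $h_i$ is the number of integral points of $[1,d-1]^{n+2}$ with sum $(i+1)d$, so that $h_i\sim a_id^{n+1}$. In general $h_i=\pm\chi(X_x,\Omega^i)+O(1)$ by the Lefschetz theorem. By Riemann--Roch this Euler characteristic is a polynomial in $d$ whose leading term is $\deg(P)$ times the one for projective space. The estimate for $\dim B$ holds because $a_0=1/(n+1)!$.

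By \cite[\S4.4]{WeilII} the monodromy algebra over $B_C$ is $\g$, unless the monodromy is finite and the cup product is definite. The latter is excluded by the Hodge--Riemann relations, since $h_0h_1\neq0$.

We have $a_1/a_0=2^{n+1}-n-2$. For $n$ odd, $a_i=a_{n-i}<1/2$. For $n\geq6$, $a_i\leq\sup f_8=151/315<1/2$. In both cases $\sum a_i^2\leq\max a_i<1/2$. For $n=4$ the $a_i$ are $(1,26,66,26,1)/120$ and $\sum a_i^2<0.4$.
\end{proof}

\section{Galois images}\label{sec:main}

Let $\mathcal B(K,M)$ be the set of $x\in B(\Qb)$ all of whose conjugates over $\Q$ are $M$-regular points of $B(K)$. We say that $x\in B(\Qb)$ is \emph{exceptional} if the image of $\mathrm{Gal}(\Qb/\Q(x))$ is not open in the group of similitudes of $V_{x,p}$. Our main result, proved in \S\ref{sec:end}, is the following.

\begin{theorem}\label{thm:main}
For every $n\geq3$ there is an integer $M=M(n)$ with the following property. For every $\mathcal P$ and $K$, and for every $d$ which is large enough in terms of $\mathcal P$ and $q$, the exceptional points of $\mathcal B(K,M)$ are contained in a finite union of small subvarieties. In particular they are not Zariski dense in $B$.
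\end{theorem}

In the next two statements $n\geq3$ and $M=M(n)$. The first one involves no local condition on the divisors.

\begin{cor}\label{cor:pointless}
Let $e\geq1$. Assume that $K$ contains all the extensions of $\Q_p$ of degree at most $e$ and that $\mathcal P_k$ has no closed point of degree at most $M$. Then, for $d$ large, there is a dense Zariski open subset of $|\mathcal O_P(d)|$ which contains no exceptional point of degree at most $e$ over $\Q$.
\end{cor}

\begin{proof}
All the points of $B$ of degree at most $e$ belong to $\mathcal B(K,M)$.
\end{proof}

For example, if $p>n+3$ one can take for $\mathcal P$ the Fermat hypersurface of degree $\prod_{s\leq M}(q^s-1)$ in $\mathbb P^{n+2}$. Indeed, at a point with coordinates in $\mathbb F_{q^s}$, $s\leq M$, the Fermat polynomial takes a value between $1$ and $n+3$.

We say that $x$ is \emph{Hodge generic} if the Mumford--Tate group of $V_{x,\mathrm B}$ contains $G$.

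\begin{cor}\label{cor:tate}
Let $P=\mathbb P^{n+1}$ and let $d$ be large. There is a proper closed subset $Z\subset B$ such that the following hold for every $x\in\mathcal B(K,M)$ outside $Z$.
\begin{itemize}
\item[(1)] The $p$-adic cohomology of $X_x$ is a semisimple Galois representation. Over every finite extension of $\Q(x)$ the Tate conjecture with $\Q_p$-coefficients holds for $X_x^j$, for all $j$ if $n$ is odd and for all $j<r$ if $n$ is even.
\item[(2)] If $n=2j-1$, the $p$-adic Abel--Jacobi map on $\mathrm{CH}^j(X_x)_{\rm hom}$ vanishes on algebraically trivial cycles.
\end{itemize}
Moreover, up to isomorphism over $\Qb$, all but finitely many of the Hodge generic hypersurfaces in $\mathcal B(K,M)$ satisfy (1), (2) and the Mumford--Tate conjecture at $p$.
\end{cor}

\begin{proof}
Suppose that $x$ is not exceptional. Then $V_{x,p}$ is irreducible over every finite extension of $\Q(x)$, and the Tate classes in its tensor powers are invariant under $G$. In the stated range these invariants are generated by the cup product form, which is a component of the class of the diagonal cut out by algebraic projectors. This gives (1).

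Over a finite extension, an algebraically trivial cycle is the image of a divisor of degree zero on a curve $\Gamma$ under a correspondence. The induced map $\rH^1(\Gamma_{\Qb},\Q_p(1))\to V_{x,p}(j)$ is zero, because the target is irreducible and has $n+1>2$ distinct Hodge--Tate weights. This gives (2).

If $x$ is Hodge generic and not exceptional, both groups in the Mumford--Tate conjecture are generated by $G$ and the scalars. Finally, let $S$ be a small subvariety containing a Hodge generic point. On a resolution of $S$ the connected monodromy group is normal in the derived generic Mumford--Tate group \cite{Andre}, which is $G$. It is therefore trivial and the period map is constant. By the infinitesimal Torelli theorem $S$ lies in a single orbit of $\mathrm{PGL}_{n+2}$.
\end{proof}

\begin{remark}\label{rmk:earlier}
Over a fixed number field the exceptional points form a thin set \cite[\S10.6]{Serre}; see \cite{Terasoma} for the application to algebraic cycles and \cite{BBU} for the existence of algebraic points which are also Hodge generic. A thin set can be Zariski dense. When the base is a curve, Cadoret and Tamagawa \cite{CT} prove that the exceptional points of bounded degree are finite in number, using Faltings' theorems on rational points. Corollary \ref{cor:pointless} is an analogue of this statement for a complete linear system.

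The general strategy is that of Lawrence and Venkatesh \cite{LV}. We take from them the combination of $p$-adic period maps with functional transcendence, the use of purity to constrain global subrepresentations, and the idea \cite[\S12]{LV} of bounding the centralizer of Frobenius by counting points. They deal with integral points, as does \cite{LS}, and they work at a prime of good reduction. Here there is no integrality condition and the reduction at $p$ is bad. The ingredients needed for this are Propositions \ref{prop:chart} and \ref{prop:mult}.
\end{remark}

\begin{remark}
The proof does not determine the exceptional subvarieties, and it concerns only the prime $p$ at which the local condition is imposed. For $P=\mathbb P^{n+1}$ we do not know how to remove the assumption of $M$-regularity. We prove nothing about the explicit reciprocity laws which motivate \cite{ABSV}.
\end{remark}

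\section{Relation with Hyodo--Kato cohomology}\label{sec:HK}

\subsection{The Frobenius operator}\label{sec:frob}

Fix an embedding $B_{\rm st}\subset B_{\dR}$. If $W$ is a de Rham representation of $G_K$, the Weil group acts linearly on $D_{\rm pst}(W)$, and $D_{\rm pst}(W)\otimes_{\Q_p^{\rm nr}}C=D_{\dR}(W)\otimes_KC$. We denote by $\varphi$ the action of $w$ on this space. It is an automorphism of the tensor functor $W\mapsto D_{\dR}(W)\otimes_KC$. For $T$ smooth and projective over $K$, the de Rham comparison isomorphism gives an operator $\varphi$ on $\rH^i_{\dR}(T)\otimes_KC$, compatible with cup products. In particular, for $x\in B(K)$ we get a similitude $\varphi_x$ of $\mathcal E_x\otimes_KC$.

We use the following result of Colmez and Nizio\l{} \cite{CN1,CN2}. To every smooth quasi-compact dagger variety $T$ over $K$ are attached $(\varphi,N,G_K)$-modules $\rH^i_{\rm HK}(T_C)$ and isomorphisms
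$$\rH^i_{\rm HK}(T_C)\otimes_{\Q_p^{\rm nr}}C\cong\rH^i_{\dR}(T)\otimes_KC,$$
which are functorial in $T$ and extend the Hyodo--Kato theory of proper semistable schemes. Thus $w$ acts functorially on $\rH^i_{\dR}(T)\otimes_KC$. For $T$ projective this action is the operator $\varphi$ above: this is Tsuji's theorem \cite{Tsuji} in the semistable case, and follows in general by embedding the cohomology of $T$ in that of a semistable alteration \cite{dJ}.

\begin{lemma}\label{lemma:flat}
Let $A$ be a product of closed discs and closed annuli over $K$, viewed as a dagger space. Let $T\to A$ be smooth and projective, and let $\Gamma$ be the space of horizontal sections of its $i$-th relative de Rham cohomology. There is a unique operator on $\Gamma\otimes_KC$ such that evaluation at every $y\in A(K)$ intertwines it with the operator $\varphi$ of the fiber $T_y$.
\end{lemma}

\begin{proof}
By the hard Lefschetz theorem on the fibers, the Leray spectral sequence in de Rham cohomology degenerates \cite{Lefschetz}. Hence $\rH^i_{\dR}(T)\to\Gamma$ is onto. Evaluation at a point is injective on $\Gamma$, so $\Gamma\otimes C$ is the image of $\rH^i_{\dR}(T)\otimes C$ in $\prod_y\rH^i_{\dR}(T_y)\otimes C$. This map commutes with $w$.
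\end{proof}

\subsection{Explicit charts}\label{sec:charts}

A \emph{chart} of $B$ consists of the following data.
\begin{itemize}
\item[i.] A smooth affine $K$-variety with \'etale coordinates $t_1,\dots,t_b$ vanishing at a $K$-point, and a morphism to $B_K$ from the complement of the divisor $t_1\cdots t_s=0$. Here $0\leq s\leq b=\dim B$.
\item[ii.] A closed polydisc $\Delta=\mathrm{Sp}(R)$ of radius less than $1$ in these coordinates, centered at that point. We write $\Delta^*$ for the complement of the divisor and $R^*=R[(t_1\cdots t_s)^{-1}]$.
\item[iii.] A $K$-vector space $D$ with commuting nilpotent endomorphisms $N_1,\dots,N_s$, and an isomorphism of the pull-back of $(\mathcal E,\nabla)$ with
$$\Bigl(D\otimes R^*,\ \mathrm d-\sum_{i\leq s}N_i\frac{\mathrm dt_i}{t_i}\Bigr),$$
which extends to a slightly larger polydisc.
\end{itemize}
For a connection of this form, expansion in Laurent series shows that the horizontal sections over any product of annuli and discs in $\Delta^*$ are the constant vectors killed by the $N_i$. In particular the cup product is given by a constant form on $D$, and $N_i\in\g$. Let $\Fl$ be the variety of self-dual filtrations on $D_C=D\otimes_KC$ with Hodge numbers $h_i$. The Hodge filtration is a point $\Fil\in\Fl(R^*_C)$, where $R^*_C$ is the analogue of $R^*$ over $C$. For $y\in\Delta^*(K)$ we view the Frobenius operator $\varphi_y$ of the fiber as an operator on $D_C$.

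\begin{proposition}\label{prop:chart}
(1) The set $B(K)$ is covered by the images of $\Delta^*(K)$ for finitely many charts. Every point of $B(K)$ is the center of a chart with $s=0$ which is an open immersion.

(2) For every chart with $\Delta^*(K)\neq\emptyset$ there is a similitude $\varphi$ of $D_C$ such that, for every $y\in\Delta^*(K)$,
$$\varphi_y=u_y\,\varphi\,u_y^{-1}\quad\text{with}\quad u_y\in\exp(CN_1+\dots+CN_s).$$
\end{proposition}

\begin{proof}
(1) Choose a smooth compactification $\overline B$ of $B_K$ with strict normal crossing boundary. Near a point of $\overline B(K)$ choose coordinates $\tau_1,\dots,\tau_b$ in which the boundary is $\tau_1\cdots\tau_s=0$. Choose $e\geq1$ such that the $e$-th powers of the local monodromies are unipotent. Consider the coverings $\tau_i=c_it_i^e$ for $i\leq s$ and $\tau_i=t_i$ for $i>s$, where the $c_i$ run through representatives of $K^\times/(K^\times)^e$. They are finite in number, and every nearby point of $B(K)$ lifts to a $K$-point close to the origin in one of them.

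On each covering the connection has a canonical logarithmic extension with nilpotent residues. Formally at the origin this extension is isomorphic to a constant one as in iii. The homogeneous part of degree $j$ of the isomorphism is obtained from the previous ones by inverting $j\pm\mathrm{ad}(\sum N_i)$. The inverse has norm $O(|j|^{-2r})$, so the isomorphism has a positive radius of convergence. We conclude by compactness of $\overline B(K)$.

(2) For $i\leq s$ let $E_i$ be the Tate curve with parameter $t_i$ over $\Delta^*$. Its first de Rham cohomology has a basis $e_i,e_i'$ with $\nabla e_i=0$ and $\nabla e_i'=e_i\,\mathrm dt_i/t_i$. At $y\in\Delta^*(K)$ the operator $\varphi$ on it has the distinct eigenvalues $1$ and $q$. Any two points of $\Delta^*(K)$ lie in a common product of closed annuli and discs. Hence, by Lemma \ref{lemma:flat}, $e_i$ is an eigenvector with an eigenvalue $\lambda_i$ independent of $y$. Let $e_i'-l_i(y)e_i$ span the other eigenline.

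Put $\mathcal F=\mathcal E\otimes\bigotimes_{i\leq s}\mathrm{Sym}^r\rH^1_{\dR}(E_i)$. This is a direct summand of the de Rham cohomology of a smooth projective family, and the decomposition is horizontal and is preserved by $\varphi$ on each fiber. Sending $e_i$ to $1$ and $e'_i$ to a variable $\xi_i$, we write the sections of $\mathcal F$ as polynomials in the $\xi_i$. The horizontal ones are the polynomials with coefficients in $D$ killed by all the $\partial/\partial\xi_i-N_i$, namely
$$\sigma(v)=\exp\Bigl(\sum\xi_iN_i\Bigr)v,\qquad v\in D.$$
By Lemma \ref{lemma:flat} there is an operator $\psi$ on $D_C$, independent of $y$, such that the Frobenius of $\mathcal F_y$ sends $\sigma(v)$ to $\sigma(\psi v)$. Substituting $\xi_i=l_i(y)$ gives a map $\mathcal F_y\to\mathcal E_y$ which intertwines this Frobenius with $\lambda\varphi_y$, where $\lambda=\prod\lambda_i^r$. Thus $\lambda\varphi_yu_y=u_y\psi$ with $u_y=\exp(\sum l_i(y)N_i)$, and we take $\varphi=\lambda^{-1}\psi$.
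\end{proof}

\begin{remark}\label{rmk:anyfamily}
The same proof applies to the primitive cohomology of any polarized smooth projective family over a smooth $K$-variety. For $s=0$, assertion (2) is due to Shimizu \cite{Shimizu} and Betts--Stix \cite[\S3]{BS}. In \cite{ABSV} a local system is associated with a filtered Frobenius log-isocrystal on a semistable model with a horizontal divisor. Proposition \ref{prop:chart} is the part of such a structure which is visible on rational points, and it does not require a model.
\end{remark}

\section{Eigenvalues of Frobenius}\label{sec:mult}

\begin{proposition}\label{prop:mult}
For every $M$-regular point $x\in B(K)$ we have
$$m(\varphi_x)\leq r/M+O(d^n).$$
\end{proposition}

When the reduction is bad the eigenvalues have different absolute values, and a bound on the traces of the first powers of $\varphi_x$ does not control their multiplicities. We therefore separate the weights on the nearby cycles.

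Fix a prime $\ell\neq p$. Put $X=X_x$, let $\mathcal X$ be its closure in $\mathcal P_{\mathcal O_K}$, and let $\mathcal G=\mathrm R\Psi\,\Qb_\ell[n]$. This is a perverse sheaf on $\mathcal X_{\overline k}$ \cite[\S4]{Illusie}, which descends to $\mathcal X_k$ by means of $w$. It is mixed: by \cite{dJ}, after a finite extension of $K$ it is a direct summand of the direct image of the nearby cycles of a semistable scheme. Hence its simple constituents $\mathcal G_\beta$, counted with multiplicity, are pure \cite[\S5.3]{BBD}. Cohomology is taken over $\overline k$.

\subsection{A bound for Betti numbers}

The following estimate is in the spirit of \cite{SFFK}.

\begin{lemma}\label{lemma:betti}
We have $\sum_\beta\sum_{i\neq0}\dim\rH^i(\mathcal G_\beta)=O(d^n)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a perverse sheaf on $\mathbb P^N_{\overline k}$ with support of dimension at most $n$. Let $\Lambda_j$ be a geometric generic linear subspace of codimension $j$. Then $\mathcal F_j=\mathcal F|_{\Lambda_j}[-j]$ is perverse, and it is zero for $j>n$. Let $b_j(\mathcal F)$ be the sum of its Betti numbers and $e_j(\mathcal F)$ its Euler characteristic. The weak Lefschetz theorem and its dual give
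$$\sum_{i\neq0}\dim\rH^i(\mathcal F_j)\leq2b_{j+1},\qquad\text{whence}\qquad b_j\leq|e_j|+4b_{j+1}.$$
If $\Lambda'$, $\Lambda''$ are generic hyperplanes of $\Lambda_j$, the cohomology of $\mathcal F_j$ on $\Lambda_j\setminus\Lambda'$ relative to $\Lambda''$ is concentrated in degree $0$ \cite[\S3.3]{Beilinson}. Its dimension is $\gamma_j=e_j+2e_{j+1}+e_{j+2}$. So $\gamma_j$ is non-negative and additive in $\mathcal F$, and $e_j$ is a fixed linear combination of $\gamma_j,\dots,\gamma_n$. It follows that, with constants depending only on $n$,
$$\sum_\beta b_1(\mathcal G_\beta)\ll\sum_\beta\sum_{j\geq1}\gamma_j(\mathcal G_\beta)=\sum_{j\geq1}\gamma_j(\mathcal G)\ll\sum_{j\geq1}b_j(\mathcal G).$$

It remains to bound $b_j(\mathcal G)$. Let $\mathrm{Gr}$ be the Grassmannian of linear subspaces of codimension $j$ over $\mathcal O_K$, and let $I\subset\mathcal X\times\mathrm{Gr}$ be the incidence scheme. It is smooth over $\mathcal X$, and $f\colon I\to\mathrm{Gr}$ is proper. Nearby cycles commute with smooth pull-back and proper direct image. Hence the cohomology of $\mathcal G_j$ is, up to a shift, the stalk of $\mathrm R\Psi(\mathrm Rf_*\Qb_\ell)$ at a geometric generic point of $\mathrm{Gr}_{\overline k}$.

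The strict henselization of $\mathrm{Gr}_{\mathcal O_{\overline K}}$ at this point is a valuation ring of rank one, with divisible value group and separably closed residue field. The absolute Galois group of its fraction field is therefore a pro-$p$ group. The stalk consists of the invariants of this group in the cohomology of a generic linear section of $X$ of codimension $j$. Thus $b_j(\mathcal G)=O(d^{n+1-j})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mult}}

Let $\alpha$ be an eigenvalue of $w$ on $\rH^n(X_{\overline K},\Qb_\ell)=\rH^0(\mathcal G)$, of weight $\nu$ and multiplicity $\mu$. Let $\mathcal H$ be the sum of the $\mathcal G_\beta$ of weight $\nu$. By \cite{WeilII}, if $\mathcal G_\beta$ has weight $\nu'$ then $\rH^i(\mathcal G_\beta)$ is pure of weight $\nu'+i$. So $\alpha$ has multiplicity at least $\mu$ in $\rH^0(\mathcal H)$.

Choose a complex embedding. Write $\alpha=q^{\nu/2}z$, and let $q^{\nu/2}z_1,\dots,q^{\nu/2}z_{r'}$ be the eigenvalues on $\rH^0(\mathcal H)$. The numbers $z$ and $z_a$ have absolute value $1$. By Lemma \ref{lemma:betti} and the additivity of Euler characteristics, $r'\leq r+O(d^n)$.

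Let $1\leq s\leq M$. Near a point of $\mathcal X(\mathbb F_{q^s})$ the scheme $\mathcal X$ is smooth over $\mathcal O_K$. There $\mathcal H$ is $\Qb_\ell[n]$ if $\nu=n$, and is zero otherwise. The trace formula for $\mathcal H$ and Lemma \ref{lemma:betti} give
$$\Bigl|\sum_az_a^s\Bigr|\leq\#\mathcal P(\mathbb F_{q^s})+q^{sn/2}\sum_{i\neq0}\dim\rH^i(\mathcal H)=O(d^n).$$
Expanding the square, we obtain
$$\mu M^2\leq\sum_a\Bigl|\sum_{s=0}^{M-1}(z_a/z)^s\Bigr|^2=Mr'+O(d^n).$$
Hence $\mu\leq r/M+O(d^n)$.

By a theorem of Ochiai \cite{Ochiai}, for every $s\geq1$ the alternating traces of $w^s$ on the $\rH^i(X_{\overline K},\Q_\ell)$ and on the $D_{\rm pst}(\rH^i(X_{\overline K},\Q_p))$ are the same integer. So the alternating sums of the multiplicities of any eigenvalue agree. The cohomology in degrees $i\neq n$ has dimension $O(1)$, and the Proposition follows.\qed

\section{Period maps}\label{sec:ax}

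\subsection{A transcendence result}

We need a form of the Ax--Schanuel theorem of \cite{BT}. The argument below is the one of \cite{Ax} and \cite{BCFN}.

Let $S$ be an irreducible complex variety and let $(\mathcal H,\nabla)$ be a direct sum of variable or primitive de Rham cohomology bundles of smooth projective families over $S$. Let
$$\gamma\colon\mathrm{Spec}\,C[\![z_1,\dots,z_l]\!]\longrightarrow S$$
be a morphism with Zariski dense image. Trivialize $\gamma^*\mathcal H=H\otimes C[\![z]\!]$ by sections which are horizontal for the $\partial/\partial z_i$. Let $\KK$ be an algebraic closure of the fraction field of $C[\![z]\!]$. Every $C$-linear derivation $\partial$ of $\KK$, continuous or not, acts on $H\otimes\KK$ through the connection. We write this action as $\partial+\omega(\partial)$, with $\omega(\partial)\in\End(H)\otimes\KK$.

\begin{proposition}\label{prop:ax}
The image of $\omega$ is $\m\otimes\KK$ for a Lie subalgebra $\m\subset\End(H)$. There is an isomorphism of a fiber of $\mathcal H$ with $H$, respecting the summands and their polarizations, which carries the monodromy algebra into $\m$.
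\end{proposition}

\begin{proof}
The image of $\omega$ is a $\KK$-subspace. Integrability means that
$$\partial\omega(\partial')-\partial'\omega(\partial)-\omega([\partial,\partial'])+[\omega(\partial),\omega(\partial')]=0.$$
Since $\omega(\partial/\partial z_i)=0$, the image is stable under the $\partial/\partial z_i$. Their common field of constants is $C$, so the image is $\m\otimes\KK$ for a $C$-subspace $\m$. The same identity now shows that $\m$ is a Lie algebra.

The trivialization is defined over a finitely generated extension of $C(S)$ in $\KK$. It spreads out to a smooth connected variety $T$ dominating $S$. Every derivation of $C(T)$ extends to $\KK$, so the connection matrix on $T$ takes values in $\m$. The projectors onto the summands and the polarizations have constant matrices, because they are horizontal.

In this trivialization the monodromy group of $T$ is contained in the connected complex Lie group with Lie algebra $\m$. The Lie algebra of the Zariski closure of that group has derived algebra $[\m,\m]$ by \cite[Cor.~7.9]{Borel}. The monodromy algebra is semisimple, hence it is contained in $[\m,\m]\subset\m$.
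\end{proof}

\begin{cor}\label{cor:ax}
Assume that $S\subset B_C$ is not small and that $\mathcal H=\mathcal E$. If the Hodge filtration on $H\otimes\KK$ is a point of a closed subset $Z\subset\Fl$ defined over $C$, then $\dim\Fl\leq\dim Z+\dim S$.
\end{cor}

\begin{proof}
For a derivation $\partial$ let $\partial(\Fil)\in\g_\KK/\Fil^0\g_\KK$ be the derivative of the point $\Fil\in\Fl(\KK)$. These vectors span a space of dimension at most $\dim Z$. The vector $\partial(\Fil)+\omega(\partial)$ is the Kodaira--Spencer class of the restriction of $\partial$ to $C(S)$, so these sums span a space of dimension at most $\dim S$. By Proposition \ref{prop:ax} every element of $\g_\KK$ is of the form $\omega(\partial)$.
\end{proof}

\subsection{Formal germs attached to a chart}\label{sec:germs}

Consider a chart and any subset $\Sigma\subset\Delta^*(K)$. The ring $R_C^*$ is noetherian, so $\Sigma$ is a finite union of subsets $\Sigma_j$ whose ideals $\mathfrak q_j\subset R^*_C$ are prime. Completing $R^*_C/\mathfrak q_j$ at a smooth point gives an embedding in a ring $C[\![z_1,\dots,z_l]\!]$. We obtain a morphism $\gamma_j$ as above, whose image is dense in the Zariski closure $S_j\subset B_C$ of the image of $\Sigma_j$.

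The series $L_i=\log(t_i/t_i(0))$ lie in $C[\![z]\!]$, and the sections $\exp(\sum L_iN_i)v$, $v\in D_C$, are horizontal. In the trivialization that they define, the Hodge filtration is
\begin{equation}\label{eq:flatfil}
\exp\Bigl(-\sum_{i\leq s}L_iN_i\Bigr)\,\Fil\in\Fl(C[\![z]\!]).
\end{equation}

\section{Special filtrations}\label{sec:special}

In this section $n\geq3$, and $D$ is a $C$-vector space of dimension $r$ with a non-degenerate form of parity $(-1)^n$. Let $\mathcal N$ be the set of the subalgebras $\n\subset\g$ of one of the following kinds.
\begin{itemize}
\item[i.] The stabilizer of all the summands of a decomposition $D=D_1\oplus\dots\oplus D_t$, where $t\geq2$, the $D_i$ have the same dimension, and each $D_i$ is orthogonal to all the summands but one.
\item[ii.] A semisimple subalgebra different from $\g$, possibly zero, for which $D$ is isotypic.
\end{itemize}

\begin{lemma}\label{lemma:subgroups}
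The set $\mathcal N$ is a finite union of conjugacy classes of reductive subalgebras, each of dimension at most $r^2/4+O(r)$. Let $H$ be a closed irreducible group of similitudes which contains the scalars and does not contain $G$. Then $H$ normalizes an $\n\in\mathcal N$ containing $\g\cap\mathrm{Lie}\,H$.
\end{lemma}

\begin{proof}
Finiteness is clear in case i, and in case ii it is the rigidity of semisimple subalgebras \cite{Richardson}. In case i the dimension is at most $r^2/2t+r/2$.

Consider case ii. If $D$ is reducible, then $\dim\n\leq(r/2)^2$. If $D$ is irreducible and $\n$ is not simple, then $D$ is a non-trivial tensor product and $\dim\n\leq4+(r/2)^2$. If $D$ is irreducible and $\n$ is simple, then $D$ is not the natural representation of a classical algebra or its dual, because $\n\neq\g$. By Weyl's formula the other non-trivial representations have dimension $\gg(\mathrm{rank}\,\n)^2$, so $\dim\n=O(r)$.

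The group $H$ is reductive and permutes transitively the isotypic components of its identity component $H^0$. If there are several of them, they form a decomposition as in i. Otherwise the center of $H^0$ acts by scalars, and $\g\cap\mathrm{Lie}\,H$ is as in ii.
\end{proof}

\begin{definition}\label{def:special}
Let $\varphi$ be a similitude of $D$. A filtration $\Fil\in\Fl$ is \emph{$\varphi$-special} if one of the following holds.
\begin{itemize}
\item[(a)] There is a $\varphi$-stable subspace $U$ with $0<\dim U\leq r/2$, whose weights have mean at least $n/2$. Moreover either $U$ is isotropic, or $D=U\oplus U^\perp$ as a filtered space.
\item[(b)] There is a $\varphi$-stable $\n\in\mathcal N$ containing a semisimple element which preserves $\Fil$ and acts on $\mathrm{gr}^i$ by $i-n/2$.
\end{itemize}
\end{definition}

\subsection{Dimension estimates}

\begin{proposition}\label{prop:codim}
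There is $\epsilon=\epsilon(n)>0$ such that, for $d$ large and $m(\varphi)\leq\epsilon r$, the $\varphi$-special filtrations are contained in a closed subset of $\Fl$ of codimension greater than $2\dim B$.
\end{proposition}

\begin{proof}
Put $m=m(\varphi)$ and $\theta=\frac12-\sum a_i^2$, which is positive by Lemma \ref{lemma:hodge}. Take
$$\epsilon=\min\bigl(a_0/8(n+1),\ \theta/8\bigr).$$

\emph{Filtrations of type (b).} In a conjugacy class in $\mathcal N$, the $\varphi$-stable members form a variety whose tangent spaces are spaces of $\varphi$-invariants in quotients of $\g$. By (\ref{eq:hom}) it has dimension at most $mr$. For a given $\n$, the semisimple elements with prescribed eigenvalues form finitely many conjugacy classes. The filtrations that they define form finitely many flag varieties of $\n$, of dimension at most $\frac12\dim\n$. On the other hand
$$\dim\Fl=\tfrac14\Bigl(r^2-\sum h_i^2\Bigr)+O(r).$$
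By Lemma \ref{lemma:subgroups} the codimension is at least $(\theta/4-\epsilon-o(1))r^2$, while $\dim B=O(r)$.

\emph{Filtrations of type (a).} Fix $u=\dim U$. By (\ref{eq:hom}) the $\varphi$-stable subspaces of dimension $u$ form a variety of dimension at most $um$. Fix $U$, and let $\mathfrak p\subset\g$ be the Lie algebra of its stabilizer. This stabilizer has finitely many orbits on the filtrations under consideration, by the Bruhat decomposition in the isotropic case and by Witt's theorem in the other. Each of these filtrations is split by a grading compatible with $U$ and with the form. The codimension $c$ of its orbit is the number of negative weights of $\g/\mathfrak p$. It suffices to show that $c-um>2\dim B$.

Put $U'=U^\perp/(U\cap U^\perp)$. As a graded space, $\g/\mathfrak p$ is $\Hom(U,U')$ if $U$ is non-degenerate. If $U$ is isotropic, it is the sum of $\Hom(U,U')$ and of the symmetric or the alternating part of $\Hom(U,D/U^\perp)$. Let $\Psi$ be the number of pairs formed by a weight of $U$ and a strictly smaller weight of $D/U$. In both cases $c\geq(\Psi-u)/2$.

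The weights lie in $[0,n]$, and those below $n/2$ are at most $(n-1)/2$. Hence the number $u^+$ of weights of $U$ which are at least $n/2$ satisfies $u^+\geq u/(n+1)$. Symmetrically, $D/U$ has at least $(r-u)/(n+1)$ weights which are at most $n/2$.

Suppose that $u\leq a_0r$. Since $n\geq3$, the space $U'$ has at least $h_0+h_1-2u$ weights below $n/2$. For $d$ large this number is at least $9a_0r$, by Lemma \ref{lemma:hodge}. Thus
$$c-um\geq u^+\bigl(9a_0r-(n+1)m\bigr)\geq8a_0r>2\dim B.$$

Suppose that $a_0r<u\leq r/2$. If $D/U$ has at least $h_0/2$ weights equal to $0$, then $\Psi\geq u^+h_0/2$. Otherwise $U$ has at least $h_0/2$ weights equal to $0$. As its mean is at least $n/2$, it then has at least $h_0/2$ weights above $n/2$, and $\Psi\geq h_0(r-u)/2(n+1)$. In both cases $\Psi\geq uh_0/2(n+1)$, so that
$$c-um\geq u\Bigl(\frac{h_0}{4(n+1)}-\frac12-m\Bigr)\gg r^2.\qedhere$$
\end{proof}

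\subsection{Comparison with \'etale cohomology}

\begin{proposition}\label{prop:special}
Let $x\in B(\Qb)$ be an exceptional point all of whose conjugates lie in $B(K)$. For some conjugate $x'$ of $x$, the Hodge filtration of $\mathcal E_{x'}\otimes_KC$ is $\varphi_{x'}$-special.
\end{proposition}

\begin{proof}
Put $F=\Q(x)$. Let $H$ be the group generated by the scalars and by the Zariski closure of the Galois image in $\mathrm{GL}(V_{x,p}\otimes C)$. It does not contain $G$. Otherwise the Lie algebra of the image would contain $\g$ by \cite[Cor.~7.9]{Borel}, and the image would be open because the multiplier is a non-zero power of the cyclotomic character.

Let $E\subset C$ be a large enough finite extension of $\Q_p$. On de Rham representations of $G_K$ with coefficients in $E$ consider
$$\mathbb D(W)=D_{\dR}(W)\otimes_{K\otimes E}C.$$
This is a filtered fiber functor, with the automorphism $\varphi$ of \S\ref{sec:frob}.

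Assume first that $H$ is irreducible, and take $\n$ as in Lemma \ref{lemma:subgroups}. It is defined over $E$ and is stable under Galois. On the tensor category generated by $V_{x,p}\otimes E$, the functor $\mathbb D$ is isomorphic to the forgetful functor with scalars extended to $C$, and its filtration is split by a cocharacter of the Tannakian group. The latter is contained in $H$. So $\mathbb D(\n)$ satisfies condition (b) of Definition \ref{def:special}, with $x'=x$.

Assume now that $H$ is reducible, and let $U\subset V_{x,p}\otimes E$ be a non-zero subrepresentation of minimal dimension $u$. It is isotropic or non-degenerate, and $u\leq r/2$. For an embedding $\tau\colon F\to K$ let $t_\tau$ be the sum of the weights of $\mathbb D(U)$, where $G_K$ acts through $\tau$. The determinant of $\mathrm{Ind}_F^\Q U$ is a Hodge--Tate character of $\mathrm{Gal}(\Qb/\Q)$. It is therefore the product of a character of finite order and of the power $-\sum_\tau t_\tau$ of the cyclotomic character. As $U$ is pure of weight $n$, we get
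$$2\sum_\tau t_\tau=nu\,[F:\Q].$$
Hence $t_\tau\geq nu/2$ for some $\tau$, and $\mathbb D(U)$ satisfies condition (a) with $x'=\tau(x)$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:main}}\label{sec:end}

Choose $M>1/\epsilon(n)$. By Proposition \ref{prop:mult} and Lemma \ref{lemma:hodge}, for $d$ large we have $m(\varphi_x)\leq\epsilon r$ at every $M$-regular point.

Let $\mathcal S$ be the set of $M$-regular points $x\in B(K)\cap B(\Qb)$ whose Hodge filtration is $\varphi_x$-special. By Proposition \ref{prop:special}, every exceptional point of $\mathcal B(K,M)$ has a conjugate in $\mathcal S$. It therefore suffices to cover $\mathcal S$ by finitely many small subvarieties defined over $\Qb$, and to take their conjugates.

By Proposition \ref{prop:chart}(1) we may work in one chart. Let $\Sigma\subset\Delta^*(K)$ be the inverse image of $\mathcal S$, which we may assume to be non-empty. The operator $\varphi$ of Proposition \ref{prop:chart}(2) is conjugate to $\varphi_y$ for $y\in\Sigma$, so $m(\varphi)\leq\epsilon r$. Let $Z_0\subset\Fl$ be the set of $\varphi$-special filtrations, and let $Z$ be the Zariski closure of
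$$\exp(CN_1+\dots+CN_s)\,Z_0.$$
By Proposition \ref{prop:codim}, and since $s\leq\dim B$, the codimension of $Z$ is greater than $\dim B$. For $y\in\Sigma$ the Hodge filtration lies in $u_yZ_0\subset Z$.

Decompose $\Sigma=\bigcup_j\Sigma_j$ as in \S\ref{sec:germs}. The equations of $Z$ vanish on $\Fil$ at all the points of $\Sigma_j$, hence modulo $\mathfrak q_j$. Since $Z$ is stable under the unipotent group generated by the $N_i$, the filtration (\ref{eq:flatfil}) is a point of $Z$. By Corollary \ref{cor:ax} each $S_j$ is small. It is defined over $\Qb$, being the closure of a set of algebraic points.\qed

\section{Local Galois representations}\label{sec:local}

The Tate conjecture fails over $p$-adic fields. For instance, the rational Tate module of a supersingular elliptic curve over $\Q_p$ does not change under small deformations. We show that this phenomenon disappears for the divisors considered above, because of Griffiths transversality. Let $\g_x\subset\End(V_{x,\mathrm B})$ be the Hodge structure on the Lie algebra of $G$.

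\begin{theorem}\label{thm:local}
For every $n\geq2$ there is an integer $M'=M'(n)$ such that, for $d$ large, the following holds for every $M'$-regular point $x\in B(K)$ outside a countable union of small subvarieties. Let $Y$ be any polarized smooth projective variety over $K$. Assume that the $G_K$-representation $V_{x,p}$ is a direct summand of $\rH^i_{\rm prim}(Y_{\overline K},\Q_p(j))$ for some $i$ and $j$. Then:
\begin{itemize}
\item[(1)] the Hodge structure $\g_x$ is a direct summand of $\End\bigl(\rH^i_{\rm prim}(Y(C),\Q)\bigr)$;
\item[(2)] if the two representations are isomorphic, the Hodge structure $V_{x,\mathrm B}$ is isomorphic to a Tate twist of $\rH^i_{\rm prim}(Y(C),\Q)$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose $M'>2/a_0^2$. By Proposition \ref{prop:mult}, for $d$ large every $M'$-regular point satisfies
\begin{equation}\label{eq:deep}
m(\varphi_x)\,r<h_0(h_0-1)/2 .
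\end{equation}
Every $Y$ is the fiber at a $K$-point of a polarized smooth projective family over a smooth $\Q$-variety $B'$. There are countably many such families, so we may fix one of them, as well as $i$ and $j$. By Proposition \ref{prop:chart} and Remark \ref{rmk:anyfamily}, $B(K)\times B'(K)$ is covered by countably many polydiscs on which both connections are trivial and the Frobenius operators are constant. Fix one of them, and let $(D,\varphi)$ and $(D',\varphi')$ be the two fibers over $C$, the second one twisted by $j$.

Let $\Sigma$ be the set of pairs in this polydisc which satisfy the hypotheses. Decompose it as in \S\ref{sec:germs}, fix a component $\Sigma_0$, and let $S\subset B_C\times B'_C$ be its Zariski closure. If the closure of the image of $S$ in $B_C$ is small, we add it to the excluded subvarieties. Otherwise the monodromy algebra $\m_S\subset\g\oplus\End(D')$ of the sum of the two local systems maps onto $\g$. We claim that $\m_S\to\End(D')$ is injective.

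If it is not, its kernel is a non-zero ideal of $\g$, so that $\m_S\supset\g\oplus0$. At each point of $\Sigma_0$ there are filtered maps $\iota\colon D\to D'$ and $\pi\colon D'\to D$, commuting with Frobenius, such that $\pi\iota=1$. This is a constructible condition on the two filtrations. Hence such maps exist over $\KK$ for the generic filtrations $\Fil$ and $\Fil'$.

Let $\xi\in\g_\KK$. By Proposition \ref{prop:ax} there is a derivation $\partial$ with $\omega(\partial)=(\xi,0)$. For $v\in\Fil^a$, Griffiths transversality gives
$$\partial v+\xi v\in\Fil^{a-1},\qquad(\partial\iota)v+\iota(\partial v)\in\Fil'^{\,a-1}.$$
Applying $\pi$ to the second relation and subtracting, we find that $\xi-\pi\,\partial\iota$ lies in $\Fil^{-1}\End(D_\KK)$. Since $\varphi$ and $\varphi'$ are constant, $\pi\,\partial\iota$ commutes with $\varphi$. By (\ref{eq:hom}) the space $\g_\KK/\Fil^{-1}\g_\KK$ has dimension at most $m(\varphi)r$. But $n\geq2$, so it has the quotient $\mathrm{gr}^{-n}\g_\KK$, of dimension at least $h_0(h_0-1)/2$. This contradicts (\ref{eq:deep}) and proves the claim.

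On a resolution of $S$ the monodromy algebra is normalized by the Mumford--Tate groups \cite{Andre}, so it is a sub-Hodge structure at every point. It embeds in $\End(\rH^i_{\rm prim}(Y(C),\Q))$ and maps onto $\g_x$. Polarizable Hodge structures are semisimple, and (1) follows.

In case (2), the simple factor of $\m_S$ mapping onto $\g$ acts non-trivially on a space of dimension $r$. As $r$ is large, this is its natural representation, and the other factors act trivially by Schur's lemma. The $\m_S$-equivariant maps from $V_{x,\mathrm B}$ to $\rH^i_{\rm prim}(Y(C),\Q)$ then form a sub-Hodge structure of dimension one. It is spanned by the required isomorphism.
\end{proof}

\begin{thebibliography}{ABSV}

\bibitem[ABSV]{ABSV} F.~Andreatta, M.~Bertolini, M.~Seveso, R.~Venerucci, \emph{Syntomic formalism with coefficients}, arXiv preprint (2025).

\bibitem[An]{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

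\bibitem[Ax]{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).

\bibitem[BT]{BT} B.~Bakker, J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

\bibitem[BBU]{BBU} G.~Baldi, G.~Binyamini, D.~Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem[Be]{Beilinson} A.~Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BS]{BS} L.~A.~Betts, J.~Stix, \emph{Galois sections and $p$-adic period mappings}, arXiv:2204.13674.

\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[Bo]{Borel} A.~Borel, \emph{Linear algebraic groups}, second edition, Springer (1991).

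\bibitem[CT]{CT} A.~Cadoret, A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations I, II}, Duke Math. J. 161 (2012) and 162 (2013).

\bibitem[CN1]{CN1} P.~Colmez, W.~Nizio\l, \emph{On $p$-adic comparison theorems for rigid analytic varieties, I}, M\"unster J. Math. 13 (2020).

\bibitem[CN2]{CN2} P.~Colmez, W.~Nizio\l, \emph{On the cohomology of $p$-adic analytic spaces, I: The basic comparison theorem}, J. Algebraic Geom. 34 (2025).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[De1]{Lefschetz} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[De2]{HodgeII} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[De3]{WeilII} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

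\bibitem[Il]{Illusie} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[LS]{LS} B.~Lawrence, W.~Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046.

\bibitem[LV]{LV} B.~Lawrence, A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[Oc]{Ochiai} T.~Ochiai, \emph{$\ell$-independence of the trace of monodromy}, Math. Ann. 315 (1999).

\bibitem[Ri]{Richardson} R.~W.~Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).

\bibitem[SFFK]{SFFK} W.~Sawin, A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Se]{Serre} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg (1989).

\bibitem[Sh]{Shimizu} K.~Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compositio Math. 158 (2022).

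\bibitem[Te]{Terasoma} T.~Terasoma, \emph{Complete intersections with middle Picard number $1$ defined over $\mathbb Q$}, Math. Z. 189 (1985).

\bibitem[Ts]{Tsuji} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\end{thebibliography}

\end{document}
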